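\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\R}{{\bf R}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cC}{{\cal C}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corol}[Theorem]{Corollary}

\begin{document}

\title{Sharp dispersive estimates for the Schr\"odinger equation with H\"older potentials in dimensions $n\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $n\ge4$ and $0\le s\le (n-3)/2$. Suppose that a real potential $V$ has $s$ derivatives and that those of order $j$ are $O(\langle x\rangle^{-\delta-j})$, where $\delta+s>(n+1)/2$. We prove the $L^1\to L^\infty$ dispersive estimate for $-\Delta+V$ with a loss of $(n-3)/2-s$ derivatives. Neither the loss nor the condition on $\delta$ can be improved. In particular, in every dimension there is no loss for $C^{(n-3)/2}$ potentials with $\delta>2$.
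\end{abstract}

\section{Introduction and statement of results}

Let $n\ge 4$ and set $s_n=(n-3)/2$. Write $\cC^0=L^\infty(\R^n)$, and $\cC^s=B^s_{\infty,\infty}(\R^n)$ for $s>0$. The space $\cC^s$ is the H\"older space $C^s$ if $s$ is not an integer, and it contains $C^s$ otherwise. Fix a smooth partition of unity $1=\sum_R\zeta_R$, $R=1,2,4,\dots$, where $\zeta_R\ge0$ is supported in $B_R=\{|x|<R\}$ and, for $R\ge2$, $\zeta_R(x)=\zeta(x/R)$ with $\zeta\in C_0^\infty(\R^n\setminus0)$. We consider real-valued potentials such that
\[
\|V\|_{s,\delta}:=\sup_R R^\delta\|(\zeta_RV)(R\,\cdot)\|_{\cC^s}<\infty,\tag{1.1}
\]
where
\[
0\le s\le s_n,\qquad \delta+s>(n+1)/2.\tag{1.2}
\]
For integer $s$, (1.1) holds if $|\partial^\alpha V|\le C\langle x\rangle^{-\delta-|\alpha|}$ for $|\alpha|\le s$. For any $s$, it holds if $\langle x\rangle^{\delta+s}V\in\cC^s$. Note that (1.2) implies $\delta>2$.

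Let $G_0=-\Delta$ and $G=-\Delta+V$ on $L^2(\R^n)$, and let $P_{ac}$ project onto the absolutely continuous subspace of $G$. We call zero \emph{regular} if it is neither an eigenvalue nor a resonance, that is, if $Gu=0$ has no nontrivial solution in $\dot H^1$. For $a>0$, let $\chi_a$ be a smooth function equal to $0$ on $(-\infty,a]$ and to $1$ on $[2a,\infty)$. The main result is as follows.

\begin{Theorem}
Assume (1.1) and (1.2), and put $\beta=s_n-s$. Then for every $a>0$,
\[
\|e^{itG}G^{-\beta/2}\chi_a(G)\|_{L^1\to L^\infty}\le C|t|^{-n/2},\qquad t\ne0.\tag{1.3}
\]
If zero is regular, then also
\[
\|e^{itG}\langle G\rangle^{-\beta/2}P_{ac}\|_{L^1\to L^\infty}\le C|t|^{-n/2},\qquad t\ne0.\tag{1.4}
\]
\end{Theorem}

Both the decay and the loss are optimal for every $s$.

\begin{Theorem}
{\rm (i)} There is a real $V$ with $|\partial^\alpha V|\le C_\alpha\langle x\rangle^{-(n+1)/2}$ for all $\alpha$ such that (1.3), with $a=1/2$, fails for every $\beta$. This $V$ satisfies (1.1) whenever $s\ge0$ and $\delta+s=(n+1)/2$.

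{\rm (ii)} If $0\le s<s_n$ and $0\le\beta'<s_n-s$, there is a real compactly supported $V\in\cC^s$ such that (1.3) fails with $\beta'$ in place of $\beta$.
\end{Theorem}

\begin{corol}
Let $|V(x)|\le C\langle x\rangle^{-\delta}$ with $\delta>(n+1)/2$. Let $0\le q<s_n$, $2\le p\le\frac{2(n-1-2q)}{n-3-2q}$ and $\alpha=1-2/p$. Then for every $a>0$,
\[
\|e^{itG}G^{-\alpha q/2}\chi_a(G)\|_{L^{p'}\to L^p}\le C|t|^{-\alpha n/2},\qquad t\neq0.\tag{1.5}
\]
\end{corol}

{\bf Remark 1.} For $s=0$, Vodev \cite{V} proved (1.3) when $\delta>(n+2)/2$, and Moulin and Vodev \cite{MV} proved (1.4) under the same assumption. Both papers conjecture that $\delta>(n+1)/2$ suffices. The paper \cite{MV} also conjectures that $s$ derivatives of a suitably decaying $V$ reduce the loss to $s_n-s$. Theorem 1.1 proves both statements.

{\bf Remark 2.} For $s=s_n$ there is no loss, and (1.2) reads $\delta>2$, which is the scaling threshold. The theorem also covers all $V$ with $\langle x\rangle^{(n+1)/2+\epsilon}V\in C^{(n-3)/2}$.

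{\bf Remark 3.} In \cite{V}, (1.5) is proved for $\delta>(n+2)/2$ without the endpoint value of $p$, and the endpoint is conjectured. We do not claim that this range of $p$ is optimal; the counterexamples of \cite{EGG} for $q=0$ concern $p>2n/(n-3)$. We do not treat the weighted $L^2\to L^\infty$ estimate of \cite{V}.

\medskip
When $n=3$ no regularity is needed; see Goldberg \cite{G} for $\delta>2$, and Beceanu and Goldberg \cite{BG} for a scaling-critical class. When $n\ge4$, Journ\'e, Soffer and Sogge \cite{JSS} obtained the estimate without loss assuming $\widehat V\in L^1$ and fast decay. Goldberg and Visan \cite{GV} showed that it can fail for compactly supported $V\in C^s$ if $s<s_n$.

Near this threshold, the known results concern low dimensions and require faster decay. For $n=4,5$, Cardoso, Cuevas and Vodev proved the estimate for $s>s_n$ \cite{CCV1}, and with a logarithmic loss for $s=s_n$ \cite{CCV2}. Erdo\u gan and Green \cite{EG} reached $s=s_n$ for $n=5,7$, with $\delta>(3n+5)/2$. In general dimension, the wave operator bounds of Yajima \cite{Y} and Finco and Yajima \cite{FY} give the estimate for $s>s_n+\frac{n-3}{2(n-1)}$ and $\delta>n+2$, with suitable decay of the derivatives. See \cite{CCV3} for this and for a further result in high dimensions.

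We prove Theorem 1.1 by interpolating between two multilinear bounds for the terms of the Born series. The first (Section 3) is for bounded potentials. As in \cite{V}, it rests on weighted $L^2$ resolvent estimates. The second (Section 5) is for smooth potentials. It comes from an exact formula which writes a once-scattered wave as a superposition of waves issued from mirror images of the source. Its simplest case is close to Yajima's formula \cite{Y} for the first term of the wave operator, and to the three-dimensional structure formula of Beceanu and Schlag \cite{BS}. The new point is to introduce a parameter which allows the formula to be iterated with no accumulating loss of derivatives. Bounded frequencies are handled by an operator-valued Wiener lemma, in the spirit of \cite{BG}.

\section{Preliminary estimates}

Let $\cR_0(\lambda)=(G_0-\lambda^2)^{-1}$ for ${\rm Im}\,\lambda>0$, extended by continuity to $\lambda>0$, and let $\Gamma(\lambda,|x-y|)$ be its kernel. The Hankel function $H^{(1)}_{(n-2)/2}$ has no positive zeros, and its standard expansions give, for $\lambda>0$,
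\[
\Gamma(\lambda,\rho)=e^{i\lambda\rho}b(\lambda,\rho),\qquad b(\lambda,\rho)=\rho^{2-n}b_0(\lambda\rho),
\]
\[
|b_0(u)|\asymp\langle u\rangle^{s_n},\qquad |(u\partial_u)^jb_0(u)|\le C_j\langle u\rangle^{s_n}.\tag{2.1}
\]
Moreover, $b_0(u)=c_nu^{s_n}(1+O(1/u))$ as $u\to\infty$, and $\lambda^{2-n}{\rm Im}\,\Gamma$ is an entire function of $\lambda\rho$.

Call $w(\lambda)$ an \emph{amplitude of size} $A$ if $|\partial^jw|\le AN^{-j}$ for $j\le2n$ and $\lambda\sim N$. Thus $b(\cdot,\rho)$ is an amplitude of size $Cg_N(\rho)$, where
\[
g_N(\rho)=\rho^{2-n}+N^{s_n}\rho^{-(n-1)/2}.
\]
A product of $k$ amplitudes of sizes $A_i$ has size $C^k\prod A_i$. Put
\[
e_N(t,\tau)={\bf 1}_{\{1/2\le|\tau|/(N|t|)\le8\}}+\min\big(N^2|t|,(N^2|t|)^{-1}\big).
\]
The sum of $e_N$ over $N\in2^{\bf Z}$ is bounded uniformly in $t,\tau$.

\begin{lemma}
If $N>0$ and $w$ is an amplitude of size $1$ supported in $[N/2,2N]$, then
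\[
\Big|\int e^{it\lambda^2+i\tau\lambda}w(\lambda)\lambda\,d\lambda\Big|\lesssim N^{2-n}|t|^{-n/2}\langle N\tau\rangle^{(n-1)/2}e_N(t,\tau).
\]
\end{lemma}

{\it Proof.} By scaling, take $N=1$. If $1/2\le|\tau/t|\le8$, van der Corput's lemma gives the bound $|t|^{-1/2}\lesssim|t|^{-n/2}\langle\tau\rangle^{(n-1)/2}$. Otherwise, integration by parts gives the bound $\langle t\rangle^{-n}$.
\eproof

From now on $N\ge1$ is dyadic and $F(E)=e^{itE}\psi(E/N^2)$. Here $\psi\in C_0^\infty(\R)$ is supported in $[1/4,4]$ if $N\ge2$, and in $(-\infty,4]$ if $N=1$. Our bounds for the Born terms are proportional to $\|\psi\|_{C^{2n}}$, a factor which we omit. For real $V_i$, define
\[
T_k(V_1,\dots,V_k)=\frac{2(-1)^k}{\pi}\int_0^\infty F(\lambda^2)\,{\rm Im}\big[\cR_0(\lambda)V_k\cR_0(\lambda)\cdots V_1\cR_0(\lambda)\big]\lambda\,d\lambda,
\]
where the imaginary part is that of the kernel. In particular $T_0=F(G_0)$.

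Recall that $\langle x\rangle^{-\sigma}\cR_0(\lambda)\langle x\rangle^{-\sigma}=O(\langle\lambda\rangle^{-1})$ on $L^2$ for $\sigma>1$ and ${\rm Im}\,\lambda\ge0$. Hence $T_k$, as a form on $C_0^\infty$, is continuous and multilinear in $V_i\in\langle x\rangle^{-2\sigma}L^\infty$. By Stone's formula,
\[
F(G)=\sum_{k\ge0}T_k(V,\dots,V)\tag{2.2}
\]
for all large $N$, and for all $N$ if $V$ is small in that space.

For compactly supported $V_i$, the kernel of $T_k$ at $(y,x)$ is
\[
(-1)^k\int Q(\rho_0,\dots,\rho_k)\prod_{i=1}^kV_i(z_i)\,dz_1\cdots dz_k,\tag{2.3}
\]
where $z_0=x$, $z_{k+1}=y$, $\rho_i=|z_{i+1}-z_i|$ is the length of the $i$-th \emph{link}, and
\[
Q=\frac2\pi\int_0^\infty F(\lambda^2)\,{\rm Im}\prod_{i=0}^k\Gamma(\lambda,\rho_i)\,\lambda\,d\lambda.
\]

\begin{prop}
Let $\ell=\sum\rho_i$. For $N\ge2$,
\[
|Q|\le C^{k+1}|t|^{-n/2}e_N(t,\ell)\sum_{j=0}^k\prod_{i\ne j}g_N(\rho_i).\tag{2.4}
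\]
For $N=1$ the same bound holds with $e_N$ replaced by $1$.
\end{prop}

{\it Proof.} Suppose first that the longest link satisfies $\rho_j\ge1/N$. Then
\[
g_N(\rho_j)\langle N\ell\rangle^{(n-1)/2}\lesssim(k+1)^{(n-1)/2}N^{n-2},
\]
and we apply Lemma 2.1 with $\tau=\pm\ell$. If all $\rho_i\le1/N$, write $\Gamma_i=\Gamma(\lambda,\rho_i)$ and
\[
{\rm Im}\prod_i\Gamma_i=\sum_j\Big(\prod_{i<j}\overline{\Gamma}_i\Big)({\rm Im}\,\Gamma_j)\prod_{i>j}\Gamma_i.
\]
Now $\Gamma_i$ and ${\rm Im}\,\Gamma_j$ are amplitudes of sizes $Cg_N(\rho_i)$ and $CN^{n-2}$, and we apply Lemma 2.1 with $\tau=0$. This argument works at any dyadic frequency, large or small. The case $N=1$ follows by splitting $\psi$ dyadically and summing.
\eproof

We will use the Agmon--H\"ormander estimate \cite{AH}. After scaling, it states that
\[
\|{\bf 1}_{B_R}\cR_0(\lambda){\bf 1}_{B_{R'}}\|_{L^2\to L^2}\lesssim\lambda^{-1}(RR')^{1/2},\qquad R,R'\gtrsim1/\lambda.\tag{2.5}
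\]

\begin{lemma}
Let $\lambda\ge1/2$, $1\le R'\le R$ and $m\le n$. Then
\[
\big\|{\bf 1}_{B_R}\,\partial_\lambda^m\big(e^{-i\lambda|z|}\cR_0(\lambda)\big){\bf 1}_{B_{R'}}\big\|_{L^2\to L^2}\lesssim R'^m\lambda^{-1}(RR')^{1/2},\tag{2.6}
\]
where $z$ is the output variable. Consequently, for all $R,R'\ge1$,
\[
\|{\bf 1}_{B_R}\,\partial_\lambda^m\cR_0(\lambda){\bf 1}_{B_{R'}}\|_{L^2\to L^2}\lesssim\max(R,R')^m\lambda^{-1}(RR')^{1/2}.\tag{2.7}
\]
\end{lemma}

{\it Proof.} The kernel in (2.6) is $e^{-i\lambda|z|}\Gamma(\lambda,\rho)M(z,z')$, where $\rho=|z-z'|$ and $M$ is a linear combination of the functions $(\rho-|z|)^j\,\partial_\lambda^{m-j}b/b$. Since $|M|\lesssim R'^m$, Schur's test bounds the part $\rho\lesssim1/\lambda$ by $CR'^m\lambda^{-2}$.

Split the rest smoothly into parts $\rho\sim d$, with $d$ dyadic and $1/\lambda\lesssim d\lesssim R$. Put $l=\min(d,R')$. By (2.1), on such a part $|\partial_{z'}^\alpha M|\lesssim R'^ml^{-|\alpha|}$. Cover $B_{R'}$ by cubes of side $\sim l$. On each cube, expand $M$, multiplied by smooth cutoffs, in a Fourier series in $z'$. The coefficients are functions of $z$ supported within distance $O(d)$ of the cube, and their sup norms have sum $O(R'^m)$. So (2.5) gives the bound $CR'^m\lambda^{-1}(dl)^{1/2}$ for each cube. The same bound holds for the sum over the cubes, because the supports in $z$ have bounded overlap. Summing in $d$ gives (2.6). The estimate (2.7) follows by Leibniz's rule and transposition.
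\eproof

\section{Estimates for bounded potentials}

\begin{prop}
Let $V_i$ be real and supported in $B_{R_i}$, with $R_i\ge1$ and $|V_i|\le A_i$. Let $k\ge1$. For $N\ge2$,
\[
\|T_k\|_{L^1\to L^\infty}\le C^k|t|^{-n/2}N^{s_n-(k-1)/2}(\max R_i)^{(n-2)/2}\prod A_iR_i^{3/2}.\tag{3.1}
\]
For $N\ge1$,
\[
\|T_k\|_{L^1\to L^\infty}\le C^k|t|^{-n/2}N^{s_n-(k-1)/2}\prod A_iR_i^{(n+1)/2},\tag{3.2}
\]
\[
|T_1(y,x)|\lesssim|t|^{-n/2}N^{s_n}A_1R_1^{(n+1)/2}\varepsilon_N.\tag{3.3}
\]
Here $\varepsilon_N=\varepsilon_N(R_1,t,x,y)\ge0$ satisfies $\sum_N\varepsilon_N^\theta\le C_\theta$ for every $\theta>0$.
\end{prop}

{\it Proof.} For $N\ge2$, (3.2) follows from (3.1). For $N=1$, insert Proposition 2.2 in (2.3). Removing the link $j$ leaves two chains attached to $x$ and $y$. We integrate them from their free ends, using
\[
\sup_w\int_{B_R}g_1(|z-w|)\,dz\lesssim R^{(n+1)/2},\qquad R\ge1.\tag{3.4}
\]
This gives (3.2), and also (3.3) with $\varepsilon_1=1$.

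To prove (3.3) for $N\ge2$, use (2.4), (3.4) and $g_N\le N^{s_n}g_1$. Put $D=R_1+|x|+|y|$, so that $\ell\le2D$. The indicator in $e_N(t,\ell)$ vanishes if $N|t|>4D$. If $N|t|\le D/100$, it can be nonzero only when $\rho_0,\rho_1\le8N|t|$, which forces $D\le4R_1$. The integral in (3.4) over this smaller region is $O((N|t|/D)^2R_1^{(n+1)/2})$. So we may take
\[
\varepsilon_N=(N|t|/D)^2\,{\bf 1}_{\{N|t|\le4D\}}+\min\big(N^2|t|,(N^2|t|)^{-1}\big).
\]

We turn to (3.1). Call a link \emph{short} if $\rho_i\le1/N$, and \emph{long} otherwise. By (2.4), the part of (2.3) where all links are short is at most $|t|^{-n/2}\prod(CN^{-2}A_i)$. Split the rest according to the first and the last long link, and freeze the points $z_i$ that precede the former or follow the latter. Each short link outside these two is an amplitude of size $C\rho^{2-n}$, so each frozen point contributes $CN^{-2}A_i$ on integration. If a single long link remains, Lemma 2.1 bounds its contribution by $C|t|^{-n/2}$.

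It therefore suffices, after relabelling, to bound
\[
I=\int e^{it\lambda^2}w(\lambda)P(\lambda)\lambda\,d\lambda
\]
by the right-hand side of (3.1), uniformly in $x,y$. Here $w$ is as in Lemma 2.1, and $P$ is the kernel of $\cR_0V_k\cdots V_1\cR_0$ with the first and last links restricted to be long. The conjugate term is obtained by changing the sign of $t$.

Let $R=R_j$ be the largest radius, and write $P(\lambda)=\int V_j(z)u(\lambda,z)v(\lambda,z)\,dz$. Here $u$ is the part of the chain from $x$ to $z$, and $v$ is the part from $y$ to $z$. Let $\theta_N$ be a smooth cutoff equal to $1$ on $[N/2,2N]$ and supported in $[N/4,4N]$. Write $\theta_Nu=\int e^{i\lambda\tau}\tilde u(\tau,z)\,d\tau$, and set
\[
\|u\|_\sigma=\Big\|\int\langle N\tau\rangle^\sigma|\tilde u(\tau,\cdot)|\,d\tau\Big\|_{L^2(B_R)}.
\]
We claim that for $\sigma=0$ and $\sigma=(n-1)/2$,
\[
\|u\|_\sigma\lesssim N^{s_n}R^{1/2}(NR)^\sigma\prod_{i<j}\big(CA_iR_i^{3/2}N^{-1/2}\big).\tag{3.5}
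\]

If $j=1$, then by (2.1) the inner integral is $O(N^{s_n}\rho^{-(n-1)/2}(N\rho)^\sigma)$ with $\rho=|z-x|$, and (3.5) follows. If $j>1$, put $S=\max_{i<j}R_i$. By (2.1), the $m$-th $\lambda$-derivative of $e^{-i\lambda|x|}$ times the first link has $L^2(B_{R_1})$ norm at most
\[
CR_1^mN^{s_n}R_1^{1/2}(1+|x|/R_1)^{-(n-1)/2}.
\]
Use (2.7) for the intermediate links, and (2.6) for the link that ends at $z$. For $m\le n$ we obtain
\[
\big\|\partial_\lambda^m\big(e^{-i\lambda(|x|+|z|)}\theta_Nu\big)\big\|_{L^2(B_R)}\lesssim S^mM,
\]
\[
M=N^{s_n}R^{1/2}(1+|x|/R_1)^{-(n-1)/2}\prod_{i<j}(CA_iR_i/N).
\]
By Plancherel's theorem, $\langle(\tau-|x|-|z|)/S\rangle^n\tilde u$ has norm $O(N^{1/2}M)$ in $L^2(\R\times B_R)$. The Cauchy--Schwarz inequality in $\tau$ gives
\[
\|u\|_\sigma\lesssim(NS)^{1/2}\big(N(R+|x|)\big)^\sigma M.
\]
This implies (3.5), since $R_1\le R$ and $NS\le\prod_{i<j}NR_i$.

The same bound holds for $v$, with the product over $i>j$. By Lemma 2.1,
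\[
|I|\lesssim N^{2-n}|t|^{-n/2}A_j\big(\|u\|_0\|v\|_{(n-1)/2}+\|u\|_{(n-1)/2}\|v\|_0\big).
\]
As $2-n+2s_n+(n-1)/2=s_n$, this proves (3.1).
\eproof

\section{Proof of Theorem 1.1}

The following estimate will be proved in Section 5.

\begin{prop}
Let $0<\gamma<1/3$. Let $V_i\in C_0^\infty(B_{R_i})$ be real, with $|\partial^\alpha V_i|\le A_i\mu_i^{|\alpha|}$ for $|\alpha|\le n$, where $R_i\ge1$ and $\mu_iR_i\ge1$. Then for all $k,N\ge1$,
\[
\|T_k\|_{L^1\to L^\infty}\le C^k|t|^{-n/2}N^{-\gamma}\prod A_iR_i^{(n+1)/2+2\gamma}\mu_i^{s_n+\gamma}.\tag{4.1}
\]
\end{prop}

We first combine it with Proposition 3.1.

\begin{prop}
Assume (1.1) and (1.2), and let $T_k=T_k(V,\dots,V)$. There are $C,\eta>0$, depending only on $n,s,\delta$, such that for all $N\ge1$,
\[
\|T_k\|_{L^1\to L^\infty}\le(C\|V\|_{s,\delta})^k|t|^{-n/2}N^{\beta-\eta(k-1)},\qquad k\ge2,\tag{4.2}
\]
\[
|T_1(y,x)|\le C\|V\|_{s,\delta}|t|^{-n/2}N^\beta\varepsilon'_N(t,x,y),\qquad\sum_N\varepsilon_N'\le1.\tag{4.3}
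\]
\end{prop}

{\it Proof.} Normalize $\|V\|_{s,\delta}=1$ and put $\kappa=\delta+s-(n+1)/2>0$. If $s=0$, apply (3.2) and (3.3) to the pieces $\zeta_RV$ and sum.

Let $s>0$. Choose $\varrho\in C_0^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,n$, and put $\varrho_h=h^{-n}\varrho(\cdot/h)$. For $\mu=1/R,2/R,4/R,\dots$, set
\[
V_{R,\mu}=(\zeta_RV)*(\varrho_{1/\mu}-\varrho_{2/\mu}),
\]
omitting $\varrho_{2/\mu}$ when $\mu=1/R$. Then $V=\sum V_{R,\mu}$, with absolute convergence in $\langle x\rangle^{-2\sigma}L^\infty$ for $2<2\sigma<\delta$. Each $V_{R,\mu}$ is supported in $B_{2R}$, and (1.1) gives
\[
|\partial^\alpha V_{R,\mu}|\le A\mu^{|\alpha|}\quad(|\alpha|\le n),\qquad AR^{(n+1)/2}=CR^{-\kappa}\mu^{-s}.
\]

Fix $0<\gamma<\min(\kappa,1)/3$, put $\eta=\gamma/(4s_n+4\gamma)$, and fix $0<\epsilon<\min(\gamma,\eta,s)$. Let $\vartheta=(s-\epsilon)/(s_n+\gamma)$, so that $1-\vartheta\ge4\eta$. Take the geometric mean of (4.1) and (3.2), with weights $\vartheta$ and $1-\vartheta$. This gives
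\[
\|T_k(V_{R_1,\mu_1},\dots,V_{R_k,\mu_k})\|_{L^1\to L^\infty}\le C^k|t|^{-n/2}N^{\beta+\epsilon-2\eta(k-1)}\prod R_i^{2\gamma-\kappa}\mu_i^{-\epsilon}.
\]
Since $\sum_R\sum_{\mu\ge1/R}R^{2\gamma-\kappa}\mu^{-\epsilon}<\infty$, we obtain (4.2).

For $k=1$, (4.1) and (3.3) give
\[
|T_1(V_{R,\mu})(y,x)|\lesssim|t|^{-n/2}R^{2\gamma-\kappa}\mu^{-s}\min\big(N^{-\gamma}\mu^{s_n+\gamma},N^{s_n}\varepsilon_N\big).
\]
As $0<s<s_n+\gamma$, the sum over $\mu$ is at most
\[
C|t|^{-n/2}R^{2\gamma-\kappa}N^\beta\varepsilon_N^{1-s/(s_n+\gamma)}.
\]
Summing in $R$ gives (4.3).
\eproof

\begin{prop}
Assume (1.1) and (1.2). For every $\psi\in C_0^\infty((0,\infty))$,
\[
\|e^{itG}\psi(G)\|_{L^1\to L^\infty}\le C\langle t\rangle^{-n/2}.\tag{4.4}
\]
If zero is regular, there is $\epsilon_0>0$ such that the spectrum of $G$ in $(-\epsilon_0,\infty)$ is absolutely continuous and (4.4) holds for all $\psi\in C_0^\infty((-\epsilon_0,\infty))$.
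\end{prop}

{\it Proof.} Write $V=V'+W$ with $W=\sum_{R\le R_*}\zeta_RV$, and put $G_1=G_0+V'$. Fix $\delta'<\delta$ satisfying (1.2). Then $\|V'\|_{s,\delta'}\to0$ as $R_*\to\infty$. Choose $R_*$ so large that $G_1\ge G_0/2$ (by Hardy's inequality), that (2.2) holds for $G_1$ and all $N$, and that the bounds (4.2) for $V'$ are summable in $k$.

Put $X=L^1\cap L^2$ and $Y=L^2+L^\infty$. Proposition 4.2 and the trivial $L^2$ bound give
\[
\|e^{itG_1}\varphi(G_1)\|_{X\to Y}\le C_\varphi\langle t\rangle^{-n/2},\qquad\varphi\in C_0^\infty(\R).\tag{4.5}
\]
For operator-valued functions $f(E)=\int e^{itE}\check f(t)\,dt$, set
\[
\|f\|_{\cal B}=\sup_t\langle t\rangle^{n/2}\|\check f(t)\|,\qquad\|f\|_{\cal A}=\int\|\check f(t)\|\,dt.
\]
The class ${\cal B}$ is closed under products, and
\[
\|f^j\|_{\cal B}\le j^{n/2+1}\|f\|_{\cal B}\|f\|_{\cal A}^{j-1}.\tag{4.6}
\]

Let $Z_1(E)=(G_1-E-i0)^{-1}$. If $\theta,\varphi\in C_0^\infty$ and $\varphi=1$ near ${\rm supp}\,\theta$, then
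\[
\theta(E)Z_1(E)=i\theta(E)\int_0^\infty e^{itE}e^{-itG_1}\varphi(G_1)\,dt+\theta(E)(G_1-E)^{-1}(1-\varphi(G_1)).
\]
The last term is a smooth function of $E$ with values in ${\cal L}(L^2)$. So, by (4.5), $\theta Z_1\in{\cal B}$ with values in ${\cal L}(X,Y)$. The same formula shows that the resolvent of $G_1$ is continuous in ${\cal L}(X,Y)$ up to the real axis. Multiplication by $W$ maps $Y$ to $X$, and $A(E)=WZ_1(E)$ is compact on $X$ by local elliptic regularity.

We show that $1+A(E)$ is injective, hence invertible, for $E>0$, and for $E=0$ if zero is regular. Suppose $f+A(E)f=0$. Then $f$ has compact support.
\begin{itemize}
\item If $E>0$, then $Z(E)=(G-E-i0)^{-1}$ exists on weighted $L^2$ spaces, by the limiting absorption principle and the absence of positive eigenvalues \cite{A}. The resolvent identity gives $f=(1-WZ(E))(1+A(E))f=0$.
\item If $E=0$, then $u=Z_1(0)f$ lies in $\dot H^1$ because $G_1\ge G_0/2$, and $Gu=0$. So $u=0$ and $f=0$.
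\end{itemize}
In the regular case, invertibility extends by continuity to $E>-\epsilon_0$.

Let $E_0$ be a point of invertibility, let $\theta=1$ near $0$, and put
\[
f_h(E)=\theta\big((E-E_0)/h\big)\,(A(E)-A(E_0))(1+A(E_0))^{-1}.
\]
Then $f_h\in{\cal B}$, and $\|f_h\|_{\cal A}\to0$ as $h\to0$, as in the classical proof of Wiener's lemma. By (4.6), $\sum_{j\ge1}(-f_h)^j$ converges in ${\cal B}$ for small $h$. Near $E_0$ we have $1+A=(1+f_h)(1+A(E_0))$.

A partition of unity now shows that $\psi Z=\psi Z_1(1+A)^{-1}$ belongs to ${\cal B}$, and that the resolvent of $G$ is continuous up to ${\rm supp}\,\psi$. The same holds from the lower half-plane. Stone's formula gives absolute continuity and
\[
\|e^{itG}\psi(G)\|_{X\to Y}\lesssim\langle t\rangle^{-n/2}.
\]
Since $V$ is bounded, $e^{-G}$ has a Gaussian kernel bound, so it maps $L^1$ to $X$ and $Y$ to $L^\infty$. Applying the last estimate to $e^{2E}\psi(E)$ gives (4.4).
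\eproof

{\it End of the proof of Theorem 1.1.} Let $\phi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$, and put $\psi_*(E)=\phi(E)-\phi(4E)$. Then
\[
1=\phi(4E/N_0^2)+\sum_{N\ge N_0}\psi_*(E/N^2).
\]
Take $N_0$ so large that $N_0^2\ge8a$, that (2.2) holds for $N\ge N_0$, and that $C\|V\|_{s,\delta}N_0^{-\eta}\le1/2$ in (4.2). The first term is covered by Proposition 4.3.

Let $m(E)$ be $E^{-\beta/2}$ or $\langle E\rangle^{-\beta/2}$. For $N\ge N_0$, apply (2.2) with $\psi(E)=N^\beta m(N^2E)\psi_*(E)$; these functions form a bounded set in $C_0^\infty$. Multiply by $N^{-\beta}$ and sum over $N_0\le N\le N_1$. The terms with $k=0$ add up to $e^{itG_0}$ composed with a Fourier multiplier that is bounded on $L^1$ uniformly in $N_1$. The terms with $k=1$ add up to $O(|t|^{-n/2})$ by (4.3). The others add up to $O(|t|^{-n/2}\sum_N N^{-\eta})$ by (4.2). Letting $N_1\to\infty$ proves (1.3) and (1.4).
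\eproof

Below we use \cite[Lemma A.1]{MV}: if $V=O(\langle x\rangle^{-\delta})$ with $\delta>n/2$, and $\psi\in C_0^\infty((0,\infty))$, then
\[
\|\psi(G/N^2)-\psi(G_0/N^2)\|_{L^p\to L^p}\lesssim N^{-2},\qquad N\ge1.\tag{4.7}
\]
It is stated there for $p=1$, and follows for all $p$ by duality and interpolation.

\medskip
{\it Proof of Corollary 1.3.} Bounded frequencies are covered by interpolating (4.4) with the $L^2$ bound. For large $N$, Proposition 4.2 with $s=0$ gives
\[
\|F(G)-F(G_0)\|_{L^1\to L^\infty}\lesssim N^{s_n}|t|^{-n/2}.
\]
We also have $\|F(G)-F(G_0)\|_{L^2\to L^2}\lesssim N^{-1}$, as in \cite[Theorem 3.1]{V}. Indeed, this follows from Duhamel's formula, (4.7), and the smoothing bound
\[
\int\|\langle x\rangle^{-1}e^{itG}\psi(G/N^2)f\|_{L^2}^2\,dt\lesssim N^{-1}\|f\|_{L^2}^2
\]
for $G$ and $G_0$, which is a consequence of the $O(1/\lambda)$ bound on the weighted resolvents.

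Put $S_N=e^{itG}G^{-\alpha q/2}\psi_*(G/N^2)$. By interpolation,
\[
\|S_N\|_{L^{p'}\to L^p}\lesssim N^{-\alpha q}\big(1+N^{\alpha(n-1)/2-1}\big)|t|^{-\alpha n/2}\lesssim|t|^{-\alpha n/2}
\]
in the stated range of $p$. Take $\psi\in C_0^\infty((0,\infty))$ equal to $1$ on ${\rm supp}\,\psi_*$. Since $1<p'\le2$, the Littlewood--Paley inequality for $G_0$ and (4.7) give $\sum_N\|\psi(G/N^2)f\|_{L^{p'}}^2\lesssim\|f\|_{L^{p'}}^2$. Now apply the Cauchy--Schwarz inequality to $\sum_N\langle S_N\psi(G/N^2)f,\psi(G/N^2)g\rangle$.
\eproof

\section{Proof of Proposition 4.1}

Translate so that the source point $x$ is the origin. The potentials are then supported in balls $B(c,R_i)$, where $c=-x$. All constants below are independent of $c$.

For a real $a\in H^{s_n}$ supported in $B(c,R)$, $R\ge1$, define a real function on $S^{n-1}\times\R$ by
\[
L_\omega(r)=\frac1{2(2\pi)^n}\int_{\R}e^{i\sigma r}\,\hat a(\sigma\omega)\frac{|\sigma|^{n-1}}{i\sigma}\,d\sigma.
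\]
By Fourier inversion in polar coordinates,
\[
a(z)=\int_{S^{n-1}}L_\omega'(z\cdot\omega)\,d\omega,\qquad L_{-\omega}(-r)=-L_\omega(r).\tag{5.1}
\]
We also have
\[
\big\|\langle(r-c\cdot\omega)/R\rangle L\big\|_{L^2(S^{n-1}\times\R)}\lesssim\|a\|_{\dot H^{s_n}},\qquad\|L\|_{L^2_\omega L^1_r}\lesssim R^{1/2}\|a\|_{\dot H^{s_n}}.\tag{5.2}
\]
To see this, reduce to $c=0$ and $R=1$. Plancherel's theorem gives $\|L\|_{L^2}=C\|a\|_{\dot H^{s_n}}$ and
\[
\|rL\|_{L^2}\lesssim\sum_j\|z_ja\|_{\dot H^{s_n}}+\|a\|_{\dot H^{s_n-1}}\lesssim\|a\|_{\dot H^{s_n}}.
\]
The second bound in (5.2) follows from the first by the Cauchy--Schwarz inequality.

For $q\ge0$ and ${\rm Im}\,\lambda>0$, put
\[
u_q(z)=\Gamma\big(\lambda,\sqrt{q+|z|^2}\big),\qquad p=z\cdot\omega,\qquad\Lambda=\sqrt{r^2+q},\qquad\alpha=r+\Lambda.
\]
Then $0\le\alpha\le2\Lambda$ and $\partial_r\alpha=\alpha/\Lambda$. Moreover
\[
|z-\alpha\omega|^2=|z|^2+q+2\alpha(r-p).\tag{5.3}
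\]
When $q=0$ and $r>0$, the point $\alpha\omega$ is the mirror image of the origin in the hyperplane $p=r$.

\begin{lemma}
The following identity holds in $L^1(\R^n)$:
\[
\cR_0(\lambda)(au_q)(z)=\int_{S^{n-1}}\int_{r>p}L_\omega(r)\,\Gamma(\lambda,|z-\alpha\omega|)\,\frac{\alpha}{\Lambda}\,dr\,d\omega.\tag{5.4}
\]
\end{lemma}

{\it Proof.} Since $H^{s_n}\subset L^{2n/3}$, the product $au_q$ is integrable. By (5.2) and (5.3), both sides of (5.4) are $L^1$-valued functions continuous in $a\in H^{s_n}$ and in $q\ge0$. So we may assume that $a$ is smooth and $q>0$.

Write $\Gamma(\lambda,\rho)=f(\rho^2)$ and $z=z'+p\omega$. The pole $\alpha\omega$ lies outside the half-space $p\le r$, and $\alpha-r=\Lambda$. Hence, for fixed $r$ and $\omega$,
\[
(-\Delta-\lambda^2)\big[{\bf 1}_{p<r}\Gamma(\lambda,|z-\alpha\omega|)\big]=\delta'(p-r)f(|z'|^2+\Lambda^2)-2\Lambda\,\delta(p-r)f'(|z'|^2+\Lambda^2).
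\]
Integrate against $L_\omega(r)(1+r/\Lambda)\,dr$. With $\Lambda$ now evaluated at $r=p$, the result is
\[
\partial_p\big[L_\omega(p)(1+p/\Lambda)u_q\big]-2(\Lambda+p)L_\omega(p)f'(q+|z|^2).
\]
By (5.1), the part of this expression that is even in $\omega$ is
\[
\partial_p[L_\omega(p)u_q]-2pL_\omega(p)f'(q+|z|^2)=L'_\omega(p)u_q.
\]
Its integral over the sphere is $au_q$. Since $-\Delta-\lambda^2$ is injective on $L^1$, (5.4) follows.
\eproof

In (5.4), change variables from $r$ to $q'=q+2\alpha(r-p)=\alpha^2-2\alpha p$, and put
\[
\tau=\alpha-p=\Lambda+(r-p)=\sqrt{p^2+q'}.
\]
Since $dq'=2\tau\,d\alpha$, we get
\[
\cR_0(\lambda)(au_q)=\int_q^\infty u_{q'}\,U(q',q)a\,dq',\tag{5.5}
\]
\[
U(q',q)a(z)=\int_{S^{n-1}}\Phi_\omega(z\cdot\omega)\,d\omega,\qquad\Phi_\omega(p)=\frac{L_\omega(r)}{2\tau}.
\]
Here $r=(\alpha^2-q)/(2\alpha)$ with $\alpha=p+\sqrt{p^2+q'}$. For fixed $q'>q$ we have $\partial_p\alpha=\alpha/\tau$, so
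\[
0<\frac{dr}{dp}=\frac\Lambda\tau\le1,\qquad|\Phi_\omega(p)|\,dp=\frac{|L_\omega(r)|}{2\Lambda}\,dr.\tag{5.6}
\]
The operator $U$ does not depend on $\lambda$, and (5.5) can be iterated. To estimate the iterates, we use that superpositions of plane waves are smoothing.

\begin{lemma}
Let $0\le\sigma<(n-2)/2$. There is $\eta'>0$ such that, if $\Phi_\omega=0$ for $\omega\notin\Omega$, then $\varphi(z)=\int\Phi_\omega(z\cdot\omega)\,d\omega$ satisfies
\[
\|\varphi\|_{H^\sigma(B_1)}\lesssim|\Omega|^{\eta'}\|\Phi\|_{L^2_\omega L^1_p}.
\]
\end{lemma}

{\it Proof.} Normalize the last norm to $1$. Let $\Phi_\nu$, $\nu=1,2,4,\dots$, be the Littlewood--Paley pieces of $\Phi$ in $p$, and let $\varphi_\nu$ be the corresponding pieces of $\varphi$. For $\nu\ge2$, Plancherel's theorem in polar coordinates and Bernstein's inequality give
\[
\|\varphi_\nu\|_{H^\sigma}\lesssim\nu^{\sigma-(n-1)/2}\|\Phi_\nu\|_{L^2}\lesssim\nu^{\sigma-(n-2)/2}.
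\]
For every $\nu$, the derivatives of $\varphi_\nu$ of order $j$ are $O(\nu^{1+j}|\Omega|^{1/2})$ in $L^\infty$. Hence $\|\varphi_\nu\|_{H^\sigma(B_1)}\lesssim\nu^{1+\sigma}|\Omega|^{1/2}$. Take the smaller of the two bounds and sum in $\nu$.
\eproof

For $a$ supported in $B(c,R)$, put $[a]_R=R^{1/2}\|a\|_{\dot H^{s_n+\gamma}}$. By Poincar\'e's inequality,
\[
R^{1/2}\|a\|_{\dot H^{s_n}}\lesssim R^\gamma[a]_R.\tag{5.7}
\]

\begin{lemma}
Let $V\in C_0^\infty(B(c,R'))$, where $R'\ge1$. Assume that the derivatives of $V$ of order $j\le n$ are bounded by $A\mu^j$, where $\mu R'\ge1$. Then, uniformly in $q\ge0$,
\[
\int_q^\infty[V\,U(q',q)a]_{R'}\,dq'\lesssim AR'^{(n+1)/2}\mu^{s_n+\gamma}R^{2\gamma}[a]_R.
\]
\end{lemma}

{\it Proof.} Using sharp cutoffs, split $L=\sum L^{S,M}$ with $S=R,2R,4R,\dots$ and $M\in2^{\bf Z}$. On the support of $L^{S,M}$ we require $M\le\Lambda<2M$ and $|r-c\cdot\omega|\le S$, and also $|r-c\cdot\omega|>S/2$ if $S>R$. By (5.2),
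\[
\|L^{S,M}\|_{L^2}\lesssim(R/S)\|a\|_{\dot H^{s_n}}.\tag{5.8}
\]
Fix one piece. Let $\Phi$ and $\varphi$ be the functions it defines through (5.5), and let $\Omega$ be its support in $\omega$. Set
\[
J(q',\omega)=\int_{|p-c\cdot\omega|\le R'}|\Phi_\omega(p)|\,dp.
\]
Rescale $B(c,R')$ to the unit ball. The rescaled $V$ multiplies $H^\sigma$ with norm $O(A(\mu R')^\sigma)$ for $0\le\sigma\le n$. Since $s_n+\gamma<(n-2)/2$, Lemma 5.2 gives
\[
[V\varphi]_{R'}\lesssim AR'^{(n+1)/2}\mu^{s_n+\gamma}\,|\Omega|^{\eta'}R'^{-1}\|J(q',\cdot)\|_{L^2_\omega}.\tag{5.9}
\]

Let $I(q',\omega)$ be the image of $\{|p-c\cdot\omega|\le R'\}$ under $p\mapsto r$. By (5.6) and $|r|<2M$, it meets the support of $L_\omega^{S,M}$ in a set of length $O(\min(R',S,M))$. So
\[
J(q',\omega)^2\lesssim M^{-2}\min(R',S,M)\int_{I(q',\omega)}|L_\omega^{S,M}(r)|^2\,dr.
\]
Recall that $q'=q+2\alpha(r-p)$ and $\alpha\le4M$. Hence a given $r$ belongs to $I(q',\omega)$ only for $q'$ in an interval of length $O(MR')$. Also, $J=0$ unless $q'-q\le8M(S+R')$. By the Cauchy--Schwarz inequality in $q'$,
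\begin{align*}
\int_q^\infty\|J\|_{L^2_\omega}\,dq'&\lesssim\big(R'(S+R')\min(R',S,M)\big)^{1/2}\|L^{S,M}\|_{L^2}\\
&\lesssim R'S^{1/2}\min(1,M)^{1/2}\|L^{S,M}\|_{L^2}.\tag{5.10}
\end{align*}

We claim that, for fixed $S$, the sum of $|\Omega|^{\eta'}\min(1,M)^{1/2}$ over the nonzero pieces is $O(\log2S)$. This is clear for $M\le S$. If $S<M\le|c|$, then $|c\cdot\omega|\le3M$ on $\Omega$. So $|\Omega|\lesssim M/|c|$ and the sum is geometric. Finally, $\sqrt q\le\Lambda\le\sqrt q+|c|+S$ on the support, so only $O(1)$ values $M>\max(S,|c|)$ occur. This proves the claim.

By (5.8)--(5.10), it remains to note that, by (5.7),
\[
\sum_S\log(2S)\,S^{1/2}(R/S)\|a\|_{\dot H^{s_n}}\lesssim R^{1/2}\log(2R)\|a\|_{\dot H^{s_n}}\lesssim R^{2\gamma}[a]_R.
\]
\eproof

Let $K(|x-y|)$ be the kernel of $F(G_0)$. Denote by $\Theta(a)$ the right-hand side of (5.4) with $\Gamma(\lambda,\cdot)$ replaced by $K$.

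\begin{lemma}
Uniformly in $q\ge0$ and $z\ne0$, we have $|\Theta(a)|\lesssim|t|^{-n/2}N^{-\gamma}R^\gamma[a]_R$.
\end{lemma}

{\it Proof.} Since $|K|\lesssim|t|^{-n/2}$, (5.2) gives
\[
|\Theta(a)|\lesssim|t|^{-n/2}R^{1/2}\|a\|_{\dot H^{s_n}}.\tag{5.11}
\]
With (5.7), this settles the case $N=1$.

Let $N\ge2$. The kernel $\tilde K$ of $G_0^{-1}F(G_0)$ satisfies $|\tilde K^{(j)}|\lesssim N^{j-2}|t|^{-n/2}$ for $j=0,1$, and $K=-\tilde K''-(n-1)\tilde K'/\rho$. Use the trivial bound for $\rho\le1/N$, and integrate by parts for $\rho\ge1/N$. We get
\[
\Big|\int_{\rho_1}^{\rho_2}K(\rho)\,d\rho\Big|\lesssim N^{-1}|t|^{-n/2},\qquad0\le\rho_1\le\rho_2.\tag{5.12}
\]
Put $\rho=|z-\alpha\omega|=(\tau^2+|z|^2-p^2)^{1/2}$. For $r>p$ we have $\tau\ge|r|+(r-p)\ge|p|$. So $d\rho/d\alpha=\tau/\rho$ is nondecreasing and is at least $|p|/|z|$.

Let $0<h\le1$, and suppose $|\omega\cdot z|\ge h|z|$. By (5.12) and the second mean value theorem, the integral of $K(\rho)\,d\alpha$ over any interval in $\{r>p\}$ is $O(|t|^{-n/2}/(Nh))$. For these $\omega$ we integrate by parts in $r$. The remaining $\omega$ form a set of measure $O(h)$. Applying (5.2) to $a$ and to $\nabla a$, we obtain for $a\in H^{s_n+1}$
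\[
|\Theta(a)|\lesssim|t|^{-n/2}R^{1/2}\big(h^{1/2}\|a\|_{\dot H^{s_n}}+(Nh)^{-1}\|a\|_{\dot H^{s_n+1}}\big).\tag{5.13}
\]

Now decompose $a=\sum a_\nu$, $\nu=1/R,2/R,\dots$, by mollification as in the proof of Proposition 4.2. Each $a_\nu$ is supported in $B(c,2R)$, and
\[
\|a_\nu\|_{\dot H^{s_n}}+\nu^{-1}\|a_\nu\|_{\dot H^{s_n+1}}\lesssim\nu^{-\gamma}\|a\|_{\dot H^{s_n+\gamma}},
\]
where (5.7) is used for the first piece. Apply (5.11) if $\nu\ge N$, and (5.13) with $h=(\nu/N)^{2/3}$ if $\nu<N$. The lemma follows, since $\gamma<1/3$ gives
\[
\sum_\nu\nu^{-\gamma}\min(1,(\nu/N)^{1/3})\lesssim N^{-\gamma}.
\]
\eproof

We can now prove (4.1). Set $q_0=0$, $a_1=V_1$ and $a_{i+1}=V_{i+1}U(q_i,q_{i-1})a_i$. We have $[a_1]_{R_1}\lesssim A_1R_1^{(n+1)/2}\mu_1^{s_n+\gamma}$. Applying Lemma 5.3 repeatedly gives
\[
R_k^{2\gamma}\int[a_k]_{R_k}\,dq_1\cdots dq_{k-1}\le C^k\prod A_iR_i^{(n+1)/2+2\gamma}\mu_i^{s_n+\gamma},\tag{5.14}
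\]
where the integral is over $0<q_1<\dots<q_{k-1}$. By (5.5),
\[
\cR_0V_k\cR_0\cdots\cR_0V_1u_0=\int\cR_0(\lambda)(a_ku_{q_{k-1}})\,dq_1\cdots dq_{k-1}.
\]
The left-hand side is the kernel of $\cR_0V_k\cdots V_1\cR_0$ with source at the origin.

Insert (5.4) on the right. Since $|z-\alpha\omega|\ge|z|$, (5.2) and (5.14) allow us to let $\lambda$ tend to the positive real axis by dominated convergence, for almost every $z$. All the coefficients are real and independent of $\lambda$. Taking imaginary parts and integrating against $\frac2\pi F(\lambda^2)\lambda\,d\lambda$, we get
\[
T_k(x+z,x)=(-1)^k\int\Theta(a_k)\,dq_1\cdots dq_{k-1},
\]
where $\Theta$ is taken with $q=q_{k-1}$. Lemma 5.4 and (5.14) give (4.1).
\eproof

\section{Proof of Theorem 1.2}

Fix $\psi\in C_0^\infty([1/4,4])$ with $\psi\ge0$ and $\psi(1)=1$. The potentials below satisfy the hypothesis of (4.7). Hence, if (1.3) holds with a loss $\beta'$, then
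\[
\|F(G)\|_{L^1\to L^\infty}\lesssim N^{\beta'}|t|^{-n/2}\qquad\mbox{for }N^2\ge8a.\tag{6.1}
\]

(i) Take $N=2$ and put $\theta(z)=2(|z|-z_1)$, where $z_1$ is the first coordinate of $z$. For dyadic numbers $2\le R_1<R_2<\cdots$ and a small $\epsilon>0$, let
\[
V=\epsilon\sum_{j\ge1}\zeta_{R_j}(z)|z|^{-(n+1)/2}\cos\theta(z),
\]
and let $V_J$ be the $J$-th partial sum. All derivatives of $V$ are $O(\langle z\rangle^{-(n+1)/2})$. The constants $c,C>0$ below are independent of $J$ and of the $R_j$.

Let $x=0$, $y=(4|t|,0,\dots,0)$ and $t\to-\infty$. For $z$ in a compact subset of $\R^n\setminus0$, we have $\ell=4|t|+|z|-z_1+O(1/|t|)$. Stationary phase gives, uniformly,
\[
|t|^{n/2}e^{-4i|t|}Q(|z|,|y-z|)\to c_0\,b(2,|z|)e^{i\theta(z)},\qquad c_0\ne0.
\]
Recall that $b(2,\rho)=c_1\rho^{-(n-1)/2}(1+O(1/\rho))$ with $c_1\ne0$. Also, $\int\zeta_R|z|^{-n}\cos^2\theta\,dz$ is bounded below uniformly in $R\ge2$. Hence
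\[
\lim_{t\to-\infty}|t|^{n/2}|T_1(V_J)(y,0)|\ge c\epsilon J-C.
\]
Since $(n+1)/2>3/2$, the estimate (3.1) gives
\[
|t|^{n/2}\|T_k(V_J,\dots,V_J)\|_{L^1\to L^\infty}\le k(C\epsilon)^kJ.
\]
Fix $\epsilon$ so small that (2.2) holds and $\sum_{k\ge2}k(C\epsilon)^k\le c\epsilon/2$. The kernel of $T_1$ is continuous. So there is a time $t_J$ at which
\[
|t_J|^{n/2}\|F(G_0+V_J)\|_{L^1\to L^\infty}\ge c\epsilon J/2-C.\tag{6.2}
\]

For fixed $t$, the map $V\mapsto F(G)$ is continuous from $L^\infty$ to ${\cal L}(L^1,L^\infty)$. This follows from $F(G)=e^{-G}(e^{2G}F(G))e^{-G}$ and the Feynman--Kac formula. As $\|V-V_J\|_{L^\infty}\lesssim R_{J+1}^{-(n+1)/2}$, we can choose the $R_j$ inductively so that (6.2) holds for $V$ and every $J$, with $C+1$ in place of $C$. This contradicts (6.1).

(ii) We adapt the example of Goldberg and Visan \cite{GV}. Let ${\cal Y}$ be the Banach space of real $V\in\cC^s$ supported in $\{1/2\le|z|\le2\}$. Take $x=y=0$ and $t=-1/N$. For $1/2\le\rho\le2$, stationary phase gives
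\[
Q(\rho,\rho)=N^{n-3/2}\big(c_2\rho^{-1}\psi(\rho^2)e^{iN\rho^2}+O(1/N)\big),\qquad c_2\ne0.
\]
Let $h\ge0$ be a nonzero smooth function supported near $1$. The potentials $V_N=N^{-s}h(|z|)\cos(N|z|^2)$ are bounded in ${\cal Y}$, and for large $N$,
\[
|T_1(V_N)(0,0)|\asymp N^{n-3/2-s}=N^\beta|t|^{-n/2},\qquad\beta=s_n-s.
\]

Put $\beta''=\max(\beta',\beta-\eta)<\beta$, with $\eta$ from Proposition 4.2. By the uniform boundedness principle, there is $V\in{\cal Y}$ such that $N^{-\beta''}|t|^{n/2}T_1(V)(0,0)$ is unbounded as $N\to\infty$. By (2.2) and (4.2), $F(G)-T_1$ has $L^1\to L^\infty$ norm $O(N^{\beta''}|t|^{-n/2})$ for large $N$. So (6.1) fails.
\eproof

\end{document}
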